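# On the resonances of congruence covers of Schottky surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Jakobson and Naud proposed an analogue of Selberg's eigenvalue conjecture for thin subgroups of $SL(2,\mathbb Z)$. It predicts that congruence covers of a Schottky surface with critical exponent $\delta$ eventually have no new resonances to the right of $\delta/2+\epsilon$. We show that this is false. There are Schottky subgroups, with $\delta$ bounded away from $1$, whose covers of every large prime level have new real resonances exceeding any prescribed number less than $1/2$. The resonances occur in the Weil representations of $SL(2,\mathbb F_p)$, and they are forced by the convergence of these representations to the metaplectic representation on $L^2(\mathbb R)$.

## 1. Introduction and statement of results

Selberg conjectured that congruence covers of the modular surface have no eigenvalues in $(0,1/4)$. His $3/16$ theorem has been extended to subgroups of infinite index, where resonances take over the role of eigenvalues. Gamburd [G] excluded new resonances in $\operatorname{Re}s>5/6$, and Calderón and Magee [CM] improved this bound. Uniform gaps for all Schottky subgroups were obtained in [BGS], [OW]. See [Sa], [L] for recent results in higher dimensions.

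The expected optimal bound is $\delta/2$, where $\delta$ is the critical exponent. This is supported by the density theorem of [JN2], and by the work of Magee and Naud on random covers [MN].

**Notation.** A *Schottky subgroup* $\Gamma\subset SL(2,\mathbb Z)$ is a non-elementary, finitely generated, torsion-free subgroup without parabolic elements. Set $X=\Gamma\backslash\mathbb H$. Let $\Gamma(p)$ be the kernel of reduction modulo a prime $p$, and let $X(p)=\Gamma(p)\backslash\mathbb H$. For large $p$ the deck group of $X(p)\to X$ is $SL(2,\mathbb F_p)$ [MVW].

The resolvent $R(s)=(\Delta-s(1-s))^{-1}\colon C_c^\infty\to C^\infty$ continues meromorphically to $\mathbb C$. Its poles are the *resonances*, and they lie in $\operatorname{Re}s\le\delta$ (see [B]). The ranges of the polar coefficients span the finite dimensional space of *resonant states*, whose dimension is the multiplicity. A resonance of $X(p)$ is *new* if the deck group acts non-trivially on this space.

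For prime levels the generalized Selberg conjecture of Jakobson and Naud [JN2] (cf. [MoN, §3.2]) says: *for every Schottky subgroup and every $\sigma>\delta/2$, the surface $X(p)$ has no new resonances in $\operatorname{Re}s>\sigma$ once $p$ is large.*

**Theorem 1.** *There is $\delta_0<1$ with the following property. For every $\sigma<1/2$ there is a Schottky subgroup with $\delta\le\delta_0$ such that, for all sufficiently large primes $p$, the surface $X(p)$ has a new real resonance greater than $\sigma$, of multiplicity at least $(p+1)/2$.*

Taking $\sigma>\delta_0/2$ disproves the conjecture. It fails even if one considers only real resonances and asks only for infinitely many primes.

The proof starts from an idea of Freedman and Krushkal [FK]. They observed that the Weil representations modulo $p$, viewed on the scale $\sqrt p$, converge in Fell topology to the metaplectic representation. They then passed a uniform spectral gap from the finite groups to the limit. We do the same with the conjectured gap, and show that the limit does not have it.

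The relevant groups are singled out by a variational condition. Let $\Lambda\subset SL(2,\mathbb Z)$ be the free group generated by
$$A=\begin{pmatrix}1&2\\0&1\end{pmatrix},\qquad B=\begin{pmatrix}1&0\\-2&1\end{pmatrix}.$$
Let $\theta(z)=\sum_{m\in\mathbb Z}e^{\pi im^2z}$, where $z=x+iy$. The function $h=\sqrt{2y}\,|\theta|^2$ is positive and $\Lambda$-invariant. For any subgroup $\Gamma\subset\Lambda$ and a function $\varphi$ on $\Gamma\backslash\mathbb H$, set
$$D(\varphi)=\int4|\bar\partial\varphi|^2h\,dx\,dy,\qquad \|\varphi\|_h^2=\int|\varphi|^2h\,dA,\qquad \beta(\Gamma)=\inf_{0\neq\varphi\in C_c^\infty}\frac{D(\varphi)}{\|\varphi\|_h^2},$$
where $dA$ is hyperbolic area. Thus $\beta(\Gamma)$ measures how nearly holomorphic a square integrable form $\theta\varphi$ of weight $1/2$ can be.

**Theorem 2.** *Let $\Gamma\subset\Lambda$ be a Schottky subgroup. Suppose that $\beta(\Gamma)=s_0(\frac12-s_0)$ with $\max(\frac38,\frac\delta2)<s_0\le\frac12$, and let $\sigma<s_0$. Then for all sufficiently large primes $p$ the surface $X(p)$ has a real resonance greater than $\sigma$ whose resonant states contain an irreducible representation of $SL(2,\mathbb F_p)$ of dimension $(p+1)/2$.*

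**Lemma 3.** *There is $\delta_0<1$ such that $\Lambda$ contains Schottky subgroups with $\delta\le\delta_0$ and with $\beta$ arbitrarily small.*

Theorem 1 follows at once from these two statements.

The Selberg zeta function $Z_\Gamma$ is entire, and its zeros in $\operatorname{Re}s>0$ are the resonances, counted with multiplicity [PP]. Its zeros on $[0,1]$ have bounded order, so we also obtain the following.

**Corollary 4.** *Let $0<\sigma<1/2$, and let $\Gamma$ be as in theorem 1. For all large primes $p$, the function $Z_{\Gamma(p)}/Z_\Gamma$ has a real zero greater than $\sigma$.*

The main obstacle to using [FK] is that resonances come from a non-self-adjoint problem, so approximate solutions need not lie near exact ones. We therefore detect real resonances by negative directions of a Hermitian form. This device is familiar for graphs from the Ihara–Bass formula and the Bethe Hessian [SKZ], and a related positivity criterion for scattering operators appears in [GQ]. Quadratic reciprocity, another aspect of the metaplectic group, was used in [HKRS] to disprove a different conjecture on thin groups.

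Section 2 collects the facts we need about the representations. Section 3 shows that negative directions survive approximation. Lemma 3 is proved in section 4, and theorem 2 in section 5. Some remaining problems are listed in section 6.

## 2. The metaplectic and Weil representations

This section states the convergence theorem of [FK] in the form we need, and then describes the Gaussian vectors of the limit.

Let $\mathcal F$ be the Fourier transform on $L^2(\mathbb R)$, with kernel $e^{-2\pi i\xi\xi'}$. The metaplectic representation $\mu$ of the free group $\Lambda$ on $L^2_{\rm even}(\mathbb R)$ is defined by
$$\mu(A)f(\xi)=e^{2\pi i\xi^2}f(\xi),\qquad \mu(B)=\mathcal F\mu(A)\mathcal F^{-1}.$$
For an odd prime $p$, let $\mathcal F_p$ be the unitary Fourier transform on $\ell^2(\mathbb F_p)$. The even Weil representation $\rho_p$ is an irreducible unitary representation of $SL(2,\mathbb F_p)$ on $\ell^2_{\rm even}(\mathbb F_p)$, of dimension $(p+1)/2$ [Ge]. It satisfies
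$$\rho_p(A)f(m)=e^{2\pi im^2/p}f(m),\qquad \rho_p(B)=\mathcal F_p\rho_p(A)\mathcal F_p^{-1}.$$

The next lemma is the counterpart for even functions of [FK, theorem 2].

**Lemma 5.** *For even Schwartz functions put $J_pf(m)=p^{-1/4}\sum_{k\equiv m\ (p)}f(k/\sqrt p)$. Then $\rho_p(\gamma)J_p=J_p\mu(\gamma)$ for $\gamma\in\Lambda$, and $\langle J_pf,J_pf'\rangle\to\langle f,f'\rangle$ as $p\to\infty$.*

*Proof.* The identity for $A$ is clear. Poisson summation gives $\mathcal F_pJ_p=J_p\mathcal F$, and hence the identity for $B$. In
$$\langle J_pf,J_pf'\rangle=p^{-1/2}\sum_{k\equiv k'}f(k/\sqrt p)\overline{f'(k'/\sqrt p)}$$
the diagonal terms form a Riemann sum. The rest tends to zero by rapid decay. ∎

Let $g_z(\xi)=e^{\pi iz\xi^2}$ for $z\in\mathbb H$. We have $\mu(A)g_z=g_{z+2}$ and $\mathcal Fg_z\in\mathbb Cg_{-1/z}$, so $\mu(\gamma)g_z\in\mathbb Cg_{\gamma z}$ for all $\gamma\in\Lambda$. The functional $f\mapsto\sum_mf(m)$ is $\mu$-invariant and takes the value $\theta(z)\neq0$ on $g_z$. Therefore $z\mapsto g_z/\theta(z)$ is equivariant. Its squared norm is $1/h$. A $\Gamma$-invariant function $\varphi$ thus determines
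$$v(z)=h(z)\overline{\varphi(z)}\,\frac{g_z}{\theta(z)},\qquad\text{with}\quad v(\gamma z)=\mu(\gamma)v(z),\quad \|v(z)\|^2=h|\varphi|^2. \tag{1}$$

We will need (1) in a disc coordinate centered at an arbitrary point $z_0$. Write $z=(z_0-\bar z_0w)/(1-w)$ and $j(w)=\sqrt{2y_0}/(1-w)$. Then
$$-i(z-\bar z')=(1-w\bar w')\,j(w)\overline{j(w')},\qquad \langle g_z,g_{z'}\rangle=(-i(z-\bar z'))^{-1/2}.$$
So the vectors $j^{1/2}g_z$ depend holomorphically on $w$ and have inner products $(1-w\bar w')^{-1/2}$. It follows that $j^{1/2}g_z=\sum_{n\ge0}c_nw^ne_n$, where the $e_n$ are orthonormal and $c_n^2=(\frac12)_n/n!\asymp(1+n)^{-1/2}$. Here $(a)_n$ is the rising factorial. With $F=j^{1/2}\theta\varphi$ we obtain
$$v=(1-|w|^2)^{1/2}\,\overline{F(w)}\sum_{n\ge0}c_nw^ne_n,\qquad h|\varphi|^2=(1-|w|^2)^{1/2}|F|^2. \tag{2}$$

## 3. Real resonances and Fell limits

We first reduce the resolvent equation to the convex core. The section ends with a criterion for resonances of $X(p)$ which involves only $\mu$.

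Let $\Gamma\subset\Lambda$ be a Schottky subgroup. The surface $X$ is the union of its compact convex core $K$ and finitely many funnels, with metric $dr^2+\cosh^2r\,dt^2$, $r\ge0$. We set $r=0$ on $K$.

Let $\rho$ be a unitary representation of $\Gamma$ on a separable Hilbert space. A *section* is an equivariant map from $\mathbb H$ to this space. The operator $\Omega=-i\partial_t$ is self-adjoint on $L^2$ sections over $\partial K$. The trace inequality bounds $\|(1+|\Omega|)^{1/2}u\|_{\partial K}$ by a constant times $\|u\|_{H^1(K)}$.

At frequency $\omega$, the equation $\Delta u=s(1-s)u$ in a funnel reads
$$u''+\tanh r\,u'-\omega^2\cosh^{-2}r\,u+s(1-s)u=0. \tag{3}$$
For $\operatorname{Re}s>0$ put $s_\pm=(s\pm i\omega)/2$ and $\psi_s={}_2F_1(s_+,s_-;s+\frac12;\,\cdot\,)$. The outgoing solution of (3) with value $1$ at $r=0$ is
$$E_s(\omega,r)=(\cosh r)^{-s}\,\frac{\psi_s(\cosh^{-2}r)}{\psi_s(1)},\qquad \psi_s(1)=\frac{\sqrt\pi\,\Gamma(s+\frac12)}{\Gamma(s_++\frac12)\Gamma(s_-+\frac12)}.$$
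The connection formula for ${}_2F_1$ at $1$ gives
$$N_s(\omega):=-\partial_rE_s(\omega,0)=2\,\frac{\Gamma(s_++\frac12)\Gamma(s_-+\frac12)}{\Gamma(s_+)\Gamma(s_-)}.$$
Both $E_s$ and $N_s$ are holomorphic in $s$ and positive for real $s$. Locally uniformly in $s$, and uniformly in $\omega$ and $r$,
$$|N_s(\omega)|\le C(1+|\omega|),\qquad |E_s(\omega,r)|\le Ce^{-r\operatorname{Re}s}. \tag{4}$$
The first bound is Stirling's formula. For the second, the coefficients of $\psi_s$ are products of the factors
$$\frac{(k+s/2)^2+\omega^2/4}{(k+s+\frac12)(k+1)},\qquad k=0,1,\dots$$
The modulus of this factor is at most $1+(\operatorname{Im}s)^2/(2k+\operatorname{Re}s)^2$ times its value at $\operatorname{Re}s$. Hence $|\psi_s|\le C\psi_{\operatorname{Re}s}(1)$ on $[0,1]$. Stirling's formula gives $\psi_{\operatorname{Re}s}(1)\le C|\psi_s(1)|$.

For a section $u\in H^1(K)$, let $E_su$ be its extension to $X$ by $E_s(\Omega,r)(u|_{\partial K})$. Define
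$$Q_s(u,u')=\int_K\big(\langle\nabla u,\nabla u'\rangle-s(1-s)\langle u,u'\rangle\big)\,dA+\langle N_s(\Omega)u,u'\rangle_{\partial K}.$$
This is a holomorphic family of bounded forms on $H^1(K)$. It is Hermitian for real $s>0$ and coercive for $s>1$.

Let $f$ be an $L^2$ section, let $s>1$, and put $u_s=R(s)f$. Then
$$Q_s(u_s,u)=\langle f,E_{\bar s}u\rangle_X\qquad\text{for all }u\in H^1(K). \tag{5}$$
Indeed, the energy of $E_su$ in the funnels, including the term $s(s-1)\|E_su\|^2$, equals $\langle N_s(\Omega)u,u\rangle_{\partial K}$. So $E_su\in H^1(X)$. Testing the equation for $u_s$ against $E_su$ and integrating by parts in the funnels gives (5).

If $e^{\alpha r}f\in L^2$, then by (4) the right side of (5) is holomorphic for $\operatorname{Re}s>\max(0,\frac12-\alpha)$. In that region, (5) persists under any analytic continuation of $u_s$ in $H^1(K)$.

**Lemma 6.** *Suppose that for $\rho=\mu$ and some $\sigma>0$ the form $Q_\sigma$ takes a negative value. Then for all large primes $p$ the surface $X(p)$ has a real resonance greater than $\sigma$ whose resonant states contain the dual of $\rho_p$.*

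*Proof.* Consider finite sums of sections $\sum_\gamma\chi(\gamma^{-1}z)\mu(\gamma)f$, with $\chi\in C_c^\infty(\mathbb H)$ and $f$ an even Schwartz function. They are dense in $H^1(K)$, so one of them, $u$, satisfies $Q_\sigma(u,u)<0$.

By lemma 5, $J_pu$ is a section for $\rho_p$. On each compact subset of $\mathbb H$, the values of $u$ lie in a finite dimensional space of Schwartz functions. Hence the integral over $K$ in $Q_\sigma(J_pu,J_pu)$ converges to the corresponding integral for $u$.

For the boundary term, let $m_p$ and $m$ be the spectral measures of $\Omega$ for $J_pu$ and $u$. The Fourier transform of $m_p$ is
$$t'\mapsto\int_{\partial K}\langle J_pu(t+t'),J_pu(t)\rangle\,dt.$$
By lemma 5 it converges pointwise to that of $m$, so $m_p\to m$ weakly. The second moments $\|\partial_tJ_pu\|^2_{\partial K}$ are bounded. By (4), $\int N_\sigma\,dm_p\to\int N_\sigma\,dm$. Thus $Q_\sigma(J_pu,J_pu)<0$ for all large $p$.

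Fix such a $p$, and take $\rho=\rho_p$. This representation is finite dimensional, so by Rellich's theorem the minimum of $Q_s(u,u)/\|u\|^2_{L^2(K)}$ is attained for each $s>0$. The minimum is continuous in $s$, negative at $\sigma$, and positive for $s>1$. It therefore vanishes at some $s_1>\sigma$, and a minimizer $u_1$ satisfies $Q_{s_1}(\,\cdot\,,u_1)=0$.

Choose a smooth section $f$ supported in the interior of $K$ with $\langle f,u_1\rangle\ne0$. Sections are vector valued functions on $X(p)$, so $R(s)f$ is meromorphic. By (5),
$$Q_s(R(s)f,u_1)=\langle f,u_1\rangle.$$
Hence $R(s)f$ has a pole at $s_1$. Its leading coefficient is a non-zero equivariant function. The components of this function are resonant states, and they span a copy of the dual of $\rho_p$. ∎

## 4. Forms of weight 1/2 and a triangle group

We establish some properties of $\beta$, and then construct the groups in lemma 3.

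**Lemma 7.** *If $\Gamma'$ is normal in $\Gamma\subset\Lambda$ with cyclic quotient, then $\beta(\Gamma')\le\beta(\Gamma)$. If $\Gamma$ is trivial or cyclic, then $\beta(\Gamma)\ge1/16$.*

*Proof.* For a finite quotient, lift a test function $\varphi$. For an infinite quotient, choose a smooth function $b$ on the cover which increases by $1$ under a generator of the deck group. Multiply the lift by $\chi(b/L)$, where $0\neq\chi\in C_c^\infty(\mathbb R)$. Both $D$ and $\|\cdot\|_h^2$ are then asymptotic to $L\int|\chi|^2$ times their values at $\varphi$, because the derivative of the cutoff contributes energy $O(1/L)$.

For the second statement it now suffices to treat the trivial group. Put $f=y^{1/4}\theta\varphi$ and take the Fourier transform in $x$, with dual variable $k$. The required inequality follows from the identity
$$\int_0^\infty\!\Big(\Big|f'+\Big(k-\frac1{4y}\Big)f\Big|^2-\frac{|f|^2}{16y^2}\Big)dy=\int_0^\infty\!\Big(\Big|f'+\Big(\frac k2-\frac1{2y}\Big)f\Big|^2+\frac{3k^2}4|f|^2\Big)dy,$$
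which is checked by integration by parts. ∎

**Lemma 8.** *Let $\Gamma\subset\Lambda$ be a Schottky subgroup with $\beta(\Gamma)=s_0(\frac12-s_0)$, $s_0>\frac14$. The self-adjoint operator associated with $D$ has a smooth eigenfunction $\varphi$ with eigenvalue $\beta(\Gamma)$. Moreover $\|e^{\alpha r}\varphi\|_h<\infty$ for $0<\alpha<s_0-\frac14$.*

*Proof.* Each funnel embeds in the quotient of $\mathbb H$ by a cyclic group. By lemma 7, $D\ge\frac1{16}\|\cdot\|^2_h$ on functions vanishing on $K$. The essential spectrum does not depend on a compact subset, so it lies in $[\frac1{16},\infty)$. Since $\frac1{16}-\beta=(s_0-\frac14)^2>0$, the number $\beta$ is an eigenvalue. The eigenfunction is smooth by ellipticity.

The decay follows by Agmon's argument. Let $\chi=e^{\alpha\min(r,L)}-1$, so that $|\nabla\chi|\le\alpha(\chi+1)$. Testing the eigenvalue equation against $\chi^2\varphi$ gives
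$$D(\chi\varphi)-\beta\|\chi\varphi\|_h^2=\big\||\nabla\chi|\varphi\big\|_h^2.$$
Therefore $(s_0-\frac14)\|\chi\varphi\|_h\le\alpha\|\chi\varphi\|_h+\alpha\|\varphi\|_h$. Now let $L\to\infty$. ∎

*Proof of lemma 3.* We find an infinitely generated group with $\delta<1$ and $\beta=0$, and then pass to subgroups.

Let $\Phi$ map the ideal triangle with vertices $0,1,\infty$ conformally onto a geodesic triangle in the Poincaré disc with all angles $\pi/4$. Extend $\Phi$ to $\mathbb H$ by Schwarz reflection. It is equivariant with respect to a surjection of $\Lambda$ onto the cocompact $(4,4,4)$ triangle group $\Pi$. Let $\Gamma_1$ be the kernel. The surface $\Gamma_1\backslash\mathbb H$ is tiled by the translates $gP$, $g\in\Pi$, of the ideal quadrilateral $P$ with vertices $-1,0,1,\infty$. The adjacency graph of the tiles is a Cayley graph of $\Pi$.

The Laplacian of this surface is bounded below by a positive constant (cf. [Br]). To see this, let $u$ have compact support, and put $a(g)=\|u\|_{L^2(gP)}$. An ideal polygon satisfies a Poincaré inequality, since its double has finite area and hence a spectral gap. So for adjacent tiles,
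$$|a(g)-a(g')|\le C\|\nabla u\|_{L^2(gP\cup g'P)}.$$
Since $\Pi$ is not amenable, $\sum a(g)^2\le C\sum_{g\sim g'}|a(g)-a(g')|^2$. Thus $\|u\|\le C\|\nabla u\|$. For any Fuchsian group with $\delta\ge\frac12$, the bottom of the spectrum is $\delta(1-\delta)$ [Su]. Hence the critical exponent $\delta_0$ of $\Gamma_1$ is less than $1$.

Let $\lambda\colon\Lambda\backslash\mathbb H\to\mathbb C\smallsetminus\{0,1\}$ be the modular lambda function. Choosing branches on $\mathbb H$, define the holomorphic function
$$\varphi=\lambda^{3/4}(1-\lambda)^{3/4}\,\frac{d\Phi}{d\lambda}.$$
Its fourth power is $\Gamma_1$-invariant. So $\varphi$ is invariant under a subgroup $\Gamma_2\subset\Gamma_1$ of index at most $4$. We claim that $\|\varphi\|_h<\infty$ on $\Gamma_2\backslash\mathbb H$.

Consider the cusps of $P$ where $\lambda\to0,1,\infty$. There $\Phi$ is a holomorphic function of $\lambda^{1/4}$, $(1-\lambda)^{1/4}$, $\lambda^{-1/4}$ respectively. So $|\varphi|^2$ is respectively $O(1)$, $O(1)$, $O(|\lambda|^{1/2})$. The classical identity $\lambda'=\pi i\lambda(1-\lambda)\theta^4$ gives
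$$h^2=\frac{2y|\lambda'|}{\pi|\lambda(1-\lambda)|}.$$
If $Y$ denotes the height in the cusp, then $h$ is respectively $O(Y^{1/2})$, $O(Y^{1/2})$, $O(Y^{1/2}|\lambda|^{-1/2})$. In each case $h|\varphi|^2=O(Y^{1/2})$, which is integrable over $P$.

The function $h|\varphi|^2(1-|\Phi|^2)^{-2}$ is $\Lambda$-invariant, and $\Phi(P)$ is relatively compact in the disc. Furthermore, $\sum_{g\in\Pi}(1-|gw|^2)^2$ is bounded for $w$ in a compact set, by comparison with the Euclidean areas of the translates of a ball. Summing over the tiles proves the claim.

Multiply $\varphi$ by compactly supported cutoff functions which tend to $1$ and whose gradients tend uniformly to $0$. Since $\bar\partial\varphi=0$, this shows that $\beta(\Gamma_2)=0$.

Every parabolic element of $\Lambda$ is conjugate to a power of $A$, $B$ or $AB$. So the kernel of the homomorphism $\Lambda\to\mathbb Z$ with $A,B\mapsto1$ contains none. Let $\Gamma_3$ be its intersection with $\Gamma_2$. By lemma 7, $\beta(\Gamma_3)=0$.

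Given $0<\epsilon<1/16$, choose a test function on $\Gamma_3\backslash\mathbb H$ with quotient less than $\epsilon$. Take a compact connected subsurface containing its support in the interior, and let $\Gamma\subset\Gamma_3$ be the image of its fundamental group. The subsurface lifts homeomorphically to $\Gamma\backslash\mathbb H$, so $\beta(\Gamma)<\epsilon$. The group $\Gamma$ is finitely generated and has no parabolic elements. It is non-elementary by lemma 7, and its critical exponent is at most $\delta_0$. ∎

## 5. A resonance of the metaplectic representation

In this section $\Gamma$ and $s_0$ satisfy the hypotheses of theorem 2, and $\rho=\mu$. Let $\varphi$ be the eigenfunction of lemma 8, and let $v$ be the section (1). We show that $R(s)v$ blows up at $s_0$, and deduce that $Q_s$ has a negative direction for $s$ just below $s_0$.

Denote by $M_Rv(z_0)$ the average of $v$ over the circle in $\mathbb H$ with center $z_0$ and radius $R$.

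**Lemma 9.** *The vectors $e^{(1-s_0)R}M_Rv(z_0)$ are bounded uniformly in $R$ and $z_0$. As $R\to\infty$ they converge in norm to a vector $U(z_0)$. Moreover $\langle U(z_0),v(z_0)\rangle=c\|v(z_0)\|^2$, where $c>0$ does not depend on $z_0$.*

*Proof.* Use the coordinate $w$ of section 2. Put $\eta=|w|^2$ and $\tau=\frac12-s_0\in[0,\frac18)$, so that $\beta=\tau(\frac12-\tau)$. By (2), the eigenvalue equation becomes
$$-\partial\big((1-\eta)^{1/2}\bar\partial F\big)=\beta(1-\eta)^{-3/2}F.$$
For $n\ge0$, the $n$th angular Fourier component of $F$ is $w^nG(\eta)$, where $G$ is bounded near $0$ and
$$-\big(\eta^{n+1}(1-\eta)^{1/2}G'\big)'=\beta\,\eta^n(1-\eta)^{-3/2}G.$$
The substitution $G=(1-\eta)^\tau H$ gives
$$\eta(1-\eta)H''+\big(n+1-(n+\tfrac32+2\tau)\eta\big)H'-\tau(n+\tfrac12+\tau)H=0.$$
So this component equals $a_nw^n(1-\eta)^\tau H_n(\eta)$ for a constant $a_n$, where
$$H_n={}_2F_1(\tau,\,n+\tfrac12+\tau;\,n+1;\,\cdot\,).$$

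The series $H_n$ has non-negative coefficients, and Gauss's formula gives
$$H_n(1)=\frac{n!\,\Gamma(\frac12-2\tau)}{\Gamma(n+1-\tau)\Gamma(\frac12-\tau)}\asymp(1+n)^\tau.$$
For $k\le n$ its $k$th coefficient is at least $\frac12(\tau)_k/k!$. Also $\sum_{k\le n}(\tau)_k/k!=(\tau+1)_n/n!\asymp(1+n)^\tau$. Therefore, for $N\geq4$,
$$\eta^nH_n(\eta)^2\ge cH_n(1)^2\qquad\text{whenever } n\le N\text{ and }\eta\ge1-2/N. \tag{6}$$

Next we bound the $a_n$ by the $L^2$ mass of $v$, as in [BR]. The number of $\gamma\in\Gamma$ with $d(o,\gamma o)\le R$ is $O(e^{\delta R})$ for a fixed point $o$ (see [B]). The nearest point projection onto the convex hull of the limit set is equivariant and $1$-Lipschitz, and $K$ is compact. Hence every ball of radius $R$ contains at most $Ce^{\delta R}$ points of any orbit. Since $v\in L^2(X)$,
$$\int_{B(z_0,R)}\|v\|^2dA\le Ce^{\delta R},$$
with $C$ independent of $z_0$.

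The annulus $1/N\le1-\eta\le2/N$ lies in the ball of radius $\log4N$. On it, $\|v\|^2dA$ is $4(1-\eta)^{-3/2}|F|^2$ times Euclidean area. Parseval's identity and (6) give
$$N^{1/2-2\tau}\sum_{n\le N}|a_n|^2H_n(1)^2\le CN^\delta.$$
Recall that $c_n^2\asymp(1+n)^{-1/2}$, and note that $\delta-1+2\tau=\delta-2s_0<0$. Summing over dyadic ranges yields
$$\sum_{n\ge0}c_n^2|a_n|^2H_n(1)^2\le C. \tag{7}$$

On the circle of radius $R$ we have $1-\eta=\cosh^{-2}(R/2)$. Averaging (2) over this circle gives
$$M_Rv(z_0)=(1-\eta)^{1-s_0}\sum_{n\ge0}c_n\bar a_n\,\eta^nH_n(\eta)\,e_n.$$
As $\eta\to1$, the factor $\eta^nH_n(\eta)$ increases to $H_n(1)$. So (7) gives both the bound and the convergence, with
$$U(z_0)=4^{1-s_0}\sum_{n\ge0}c_n\bar a_nH_n(1)e_n.$$
The last statement follows from $v(z_0)=\bar a_0e_0$. ∎

*Proof of theorem 2.* Let $G_s(R)$ be the Green function of $\Delta-s(1-s)$ on $\mathbb H$. It is holomorphic for $\operatorname{Re}s>0$ and has a logarithmic singularity at $R=0$. At infinity, $G_s(R)=\kappa(s)e^{-sR}(1+O(e^{-2R}))$, where $\kappa(s)>0$ for real $s>0$ (see [B]). Set
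$$u_s(z)=2\pi\int_0^\infty G_s(R)\,M_Rv(z)\sinh R\,dR.$$
For $s>1$ the kernel is integrable on $\mathbb H$, and $u_s=R(s)v$.

By lemma 9 the integral converges for $\operatorname{Re}s>s_0$, and defines a holomorphic family of bounded sections. The equation $(\Delta-s(1-s))u_s=v$ persists in this half-plane. By interior elliptic estimates the family is holomorphic in $H^1_{\rm loc}$.

Let $s$ decrease to $s_0$ along the real axis. By lemma 9, $(s-s_0)u_s$ converges pointwise and boundedly to $W=\pi\kappa(s_0)U$. The same elliptic estimates give convergence in $H^1_{\rm loc}$. Thus $W$ is smooth, and for some $c>0$,
$$\Delta W=s_0(1-s_0)W,\qquad \langle v(z),W(z)\rangle=c\|v(z)\|^2. \tag{8}$$

Since $s_0>3/8$, we can choose $\alpha$ with $\frac12-s_0<\alpha<s_0-\frac14$. By lemma 8, $e^{\alpha r}v\in L^2$. So (5) holds with $f=v$ for all $s>s_0$, and its right side is continuous at $s_0$. Multiplying (5) by $s-s_0$ and passing to the limit gives
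$$Q_{s_0}(W,\,\cdot\,)=0. \tag{9}$$

By (8), (9) and Green's formula on $K$, we have $\partial_rW=-N_{s_0}(\Omega)W$ on $\partial K$. In the funnels, $W$ and $E_{s_0}W$ therefore solve (3), with $\Omega$ in place of $\omega$, and have the same Cauchy data. After projection onto a bounded spectral interval of $\Omega$, this is a linear ordinary differential equation with bounded coefficients. Hence $W=E_{s_0}W$.

Now take $u=W$ in (5). By (9) and the symmetry of $Q_{s_0}$,
$$\frac{Q_s-Q_{s_0}}{s-s_0}\big((s-s_0)u_s,\,W\big)=\langle v,E_sW\rangle_X.$$
Letting $s\to s_0$ and using (8), we obtain
$$\frac{d}{ds}\Big|_{s=s_0}Q_s(W,W)=\langle v,W\rangle_X=c\,\|v\|^2_{L^2(X)}>0.$$
Since $Q_{s_0}(W,W)=0$, it follows that $Q_\sigma(W,W)<0$ for all $\sigma<s_0$ sufficiently close to $s_0$. Lemma 6 completes the proof. ∎

## 6. Comments and questions

**1. Smaller covers.** The delta function at $0\in\mathbb F_p$ is fixed, in $\rho_p$, by the upper triangular matrices whose diagonal entries are squares. So the resonances of theorem 1 already occur on an intermediate cover of degree $2(p+1)$. This is a double cover of the surface corresponding to $\Gamma\cap\Gamma_0(p)$. Our argument says nothing about the latter surface, and the bound $\delta/2$ may still hold for it.

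**2. What remains of the conjecture.** Theorem 2 does not guarantee resonances to the right of $1/2$, so it leaves open the existence of new $L^2$ eigenvalues. It also has no bearing on the essential spectral gap conjecture for a single surface [JN1]. It is natural to ask whether the bound $\delta/2$ becomes true once the representations of dimension $(p\pm1)/2$ are excluded.

**3. Location of the resonances.** We have shown that the largest new real resonance is at least $s_0-o(1)$ as $p\to\infty$. Does the largest real resonance attached to $\rho_p$ converge to $s_0$? This would require an upper bound, which Fell convergence does not provide.
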